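\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\F{\mathcal{F}}
\newcommand\Z{\mathcal{Z}}
\newcommand\res{{\upharpoonright}}

\title{$PFA$ Implies $AD_\R$ in the Derived Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a conjecture of Levinson, Trang and Wilson: under $PFA$, the derived model at any limit of Woodin cardinals $\kappa$ satisfies $AD_\R$, and its $\Theta$ is less than $\kappa^+$. There is no restriction on the cofinality of $\kappa$, and we assume neither mouse capturing nor the failure of $LSA$. The same conclusions hold, without $PFA$, at every limit of Woodin cardinals above a supercompact cardinal. The proof uses guessing models in place of fine structure.
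\end{abstract}

\section{Introduction}

Woodin's derived model theorem attaches a model $D(V,\kappa)$ of $AD^+$ to each limit of Woodin cardinals $\kappa$. How much determinacy holds there depends on $V$. Woodin showed that $D(V,\kappa)\models AD_\R$ if $\kappa$ is also a limit of $<\kappa$-strong cardinals, and Wilson obtained the same conclusion if $\kappa$ is $Col(\kappa,\kappa^+)$-indestructibly weakly compact (see \cite{LTW}). Extending an earlier conjecture of Wilson, \cite{LTW} proposes that under $PFA$ nothing more needs to be assumed about $\kappa$.

\begin{conjecture}[Levinson, Trang, Wilson]\label{conj}
Assume $PFA$. For every limit of Woodin cardinals $\kappa$,
\begin{enumerate}
\item $\Theta^{D(V,\kappa)}<\kappa^+$, and
\item $D(V,\kappa)\models AD_\R$.
\end{enumerate}
\end{conjecture}

Several cases were known. Wilson used Viale's covering matrices to prove $\Theta_0^{D(V,\kappa)}<\kappa^+$ when $cof(\kappa)=\omega$. Levinson and Trang \cite{LT} proved (1) for the ``old'' derived model, and for $D(V,\kappa)$ under forms of mouse capturing. The closest earlier work is \cite{LTW}. It proves (1) when $cof(\kappa)=\omega$ and $D(V,\kappa)\nvDash LSA$. Towards (2), it shows for regular $\kappa$ that $D(V,\kappa)$ is not a model of the form $L(Lp^\Sigma(\R))$ satisfying a version of mouse capturing. We prove the whole conjecture.

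\begin{theorem}[$PFA$]\label{main}
Let $\kappa$ be a limit of Woodin cardinals. Then every set of reals in $D(V,\kappa)$ belongs to $Hom^*$. Consequently $D(V,\kappa)\models AD_\R$ and $\Theta^{D(V,\kappa)}<\kappa^+$. Moreover, $\Theta^{D(V,\kappa)}$ has the same cofinality as $\kappa$ in $V$.
\end{theorem}

So under $PFA$ the old and new derived models coincide, and no derived model satisfies $LSA$. The latter answers a question left open in \cite{LTW}. Corollary \ref{supercompact} gives the same conclusions for $\kappa$ above a supercompact cardinal.

Here is the plan. If the theorem fails, there is a tree $T$ which does not become $<\kappa$-absolutely complemented after any small collapse. Sections \ref{sec:inv} and \ref{sec:trees} describe such a $T$ by a parameter lying in both $V$ and the derived model, and give a criterion for a tree to be complemented. Section \ref{sec:hulls} shows how to enlarge a guessing model so that its transitive collapse $P$ has the same symmetric reals as $V$. The version $\bar T$ of $T$ over $P$ turns out to be weakly homogeneous in the derived model of $V$. The measures witnessing this leave traces in $P$, which are analyzed with the tools of Section \ref{sec:cone}. In Section \ref{sec:omega} the guessing property shows that these traces are covered by a small set in $P$. This lets $P$ complement $\bar T$, a contradiction. That argument is for $cof(\kappa)=\omega$, and Section \ref{sec:general} reduces the other cofinalities to it.

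Several ideas are borrowed. Symmetrizing over finite changes of a generic is taken from \cite{LT,LTW}. Our complementing trees are a variant of the Martin--Solovay tree. Studying measures through their traces on countable sets is due to Martin, and obtaining complements from failures of covering is a theme of Wilson's \cite{Wthesis,WuB}. The sets $K$ of Section \ref{sec:cone} are a local form of Wilson's covering matrices. Section \ref{sec:hulls} uses Woodin's end-extension technique to imitate, inside $V$, the genericity iterations of \cite{Stfree}. Guessing models come from Viale and Wei\ss\ \cite{VW}, and were first used to obtain models of determinacy by Trang \cite{Tr}.

\section{Invariant Sets}\label{sec:inv}

Throughout, $\kappa$ is a limit of Woodin cardinals, $G\subseteq Col(\omega,<\kappa)$ is generic over $V$, and $\R^*=\bigcup_{\alpha<\kappa}\R^{V[G\res\alpha]}$. We write $G(\gamma):\omega\to\gamma$ for the $\gamma$th column of $G$. The derived model is $D=D(V,\kappa)=L(\mathcal A,\R^*)$, where
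\[\mathcal A=\{A\subseteq\R^*: A\in V(\R^*)\text{ and }L(A,\R^*)\models AD^+\}.\]
$Hom^*$ consists of the sets $p[T]\cap\R^*$ such that $T$ is a $<\kappa$-absolutely complemented tree in some $V[G\res\alpha]$. By Woodin's derived model theorem, $D\models AD^+$ and $Hom^*$ is the class of Suslin-co-Suslin sets of $D$ (see \cite{Stdm,Zhu}).

We use three standard facts without comment. A poset of size $\alpha$ which makes $\alpha$ countable is equivalent to $Col(\omega,\alpha)$. If $h\in V(\R^*)$ is $V$-generic for a poset of size $<\kappa$, then $V(\R^*)$ is also a symmetric collapse of $V[h]$. An inner model of a model of $AD^+$ with the same reals satisfies $AD^+$. We also need the following results.

\begin{fact}\label{facts}
Assume $AD^+ + V=L(P(\R))$.
\begin{enumerate}
\item\label{f:suslin} (See \cite{Ja,La23}.) If every set of reals is Suslin, then $AD_\R$ holds. Otherwise there is a largest Suslin cardinal $\delta$, and there is a norm $\varphi$ from a set of reals $U$ onto $\delta$ such that $U$ is not co-Suslin and the following relations are $\delta$-Suslin:
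\begin{align*}
x\leq^*x'&\iff x\in U\wedge(x'\notin U\vee\varphi(x)\leq\varphi(x')),\\
x<^*x'&\iff x\in U\wedge(x'\notin U\vee\varphi(x)<\varphi(x')).
\end{align*}
\item\label{f:wh} (Martin, Woodin \cite{MW}.) If $\lambda$ is less than some Suslin cardinal, then every tree $T$ on $\omega\times\lambda$ is weakly homogeneous. That is, there are countably complete measures $\langle\mu_n:n<\omega\rangle$ on $\lambda^{<\omega}$ such that for every $x\in p[T]$ there is a tower $\langle\mu_{n_i}:i<\omega\rangle$ with the following property: whenever $B_i\in\mu_{n_i}$ for all $i$, there is $f$ such that $(x,f)\in[T]$ and $f\res i\in B_i$ for all $i$.
\item\label{f:ch} (See \cite[Section 5]{KW}.) For every set of ordinals $S$, $L[S,y]\models CH$ for a Turing cone of reals $y$.
\item\label{f:pointed} (Martin; see \cite{MSS}.) Every set of reals which is cofinal in the Turing degrees contains all the branches of some pointed perfect tree.\footnote{A perfect tree is pointed if it is recursive in each of its branches.}
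\end{enumerate}
\end{fact}

\begin{definition}
A set $a\in V[G]$ is invariant if it has a name $\dot a$ such that $\dot a_{G'}=a$ for every $G'$ obtained from $G$ by changing finitely many values.
\end{definition}

Anything definable in $V(\R^*)$ from invariant sets and members of $V$ is invariant. An invariant set of ordinals belongs to $V$, because a finite change of $G$ can be made to contain any given condition. For $g:\omega\to\gamma$ and $q\in\gamma^{<\omega}$, let $g_q$ be the result of overwriting the first $lh(q)$ values of $g$ by $q$.

\begin{lemma}\label{orbits}
Suppose $a\in V\cap D$ and $D\models\exists A\subseteq\R\,\psi(A,a)$. Then there are an uncountable cardinal $\gamma<\kappa$ and a map $h\mapsto A_h$, definable in $V(\R^*)$ from parameters in $V$, such that
\begin{enumerate}
\item $D\models\psi(A_h,a)$ for every $V$-generic $h:\omega\to\gamma$ in $V(\R^*)$, and
\item for some such generic $g$, the sequence $\langle A_{g_q}:q\in\gamma^{<\omega}\rangle$ is in $D$ and its range is invariant.
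\end{enumerate}
\end{lemma}
\begin{proof}
Take any witness, and let $w$ be its Wadge rank. It is definable in $V(\R^*)$ from parameters in $V$ and a generic $h:\omega\to\gamma$, for some $\gamma<\kappa$. Some initial segment $q_0$ of $h$ forces that this definition gives a witness of Wadge rank $w$. Applying the definition to $q_0{}^\frown h$ instead of $h$, we get a map $h\mapsto A_h$ which gives a witness of rank $w$ for every generic $h$.

Fix $B\in D$ of Wadge rank greater than $w$. Increasing $\gamma$, we may assume that $\gamma$ is an uncountable cardinal and that $B$ is definable in $V(\R^*)$ from $G\res\gamma$ and parameters in $V$. Let $g=G(\gamma)$. There are $\alpha\in(\gamma,\kappa)$ and a condition in $G$ forcing that a real of $V[G\res\alpha]$ codes a Wadge reduction of $A_g$ to $B$. Let $q_1$ be an initial segment of $g$ containing the part of this condition in column $\gamma$. For $q\supseteq q_1$, replacing $g$ by $g_q$ changes neither $B$ nor $V[G\res\alpha]$. So $A_{g_q}$ is also reducible to $B$ by a real of $V[G\res\alpha]$.

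Since $\R^{V[G\res\alpha]}$ is countable in $V(\R^*)$, a single real in $\R^*$ codes such a reduction for each $q\supseteq q_1$. Hence $\langle A_{g_q}:q\supseteq q_1\rangle\in D$. The range of this sequence depends on $g$ only modulo finite changes, so it is invariant. To finish, replace $A_h$ by $A_{q_1{}^\frown h}$, and $g$ by its tail after $q_1$.
\end{proof}

\begin{remark}
In \cite[Theorem 2.4]{LTW}, the assumption $D\nvDash LSA$ serves only to collect the sets $A_{g_q}$ into one set of $D$. Lemma \ref{orbits} therefore removes that assumption from the covering matrix theorem as well.
\end{remark}

\section{Complementing Trees}\label{sec:trees}

Say a tree $T$ is \emph{$\beta$-complemented} if there is a tree $R$ such that $p[T]$ and $p[R]$ partition the reals of every $Col(\omega,\beta)$-extension. Suppose $T$ is a tree on $\omega\times\delta$, $s\in\delta^{<\omega}$ and $x\notin p[T]$. Let $r(x,s)$ be the rank of $s$ in the wellfounded tree $T_x$, with $r(x,s)=-1$ if $s\notin T_x$.

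\begin{definition}
Consider pairs $(q,\tau)$, where $q\in Col(\omega,\beta)$ and $\tau$ is a nice $Col(\omega,\beta)$-name for a real. The $\beta$-type $t_\beta(s)$ of $s$ is the following relation on such pairs: $(q,\tau)$ is related to $(q',\tau')$ if, for some $\xi$,
\[q\Vdash\tau\notin p[T]\wedge r(\tau,s)=\xi\quad\text{and}\quad q'\Vdash\tau'\notin p[T]\wedge r(\tau',s)=\xi.\]
For a set $\Z$ of $\beta$-types, let
\[T\res\Z=\{(v,s)\in T: t_\beta(s\res i)\in\Z\text{ for all }i\leq lh(s)\}.\]
\end{definition}

\begin{remark}\label{pattern}
Let $h$ be generic for $Col(\omega,\beta)$. Then $(q,\tau)$ and $(q',\tau')$ are related by $t_\beta(s)$ if and only if, for all finite modifications $h_0\supseteq q$ and $h_1\supseteq q'$ of $h$, the reals $\tau_{h_0}$ and $\tau'_{h_1}$ are outside $p[T]$ and $r(\tau_{h_0},s)=r(\tau'_{h_1},s)$. So two nodes have the same $\beta$-type if they induce the same equivalence relation ``$r(x,s)=r(x',s)$'' on $\R^{V[h]}\setminus p[T]$.
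\end{remark}

\begin{lemma}\label{complement}
Let $\alpha\leq\beta$ be infinite cardinals, $\Z$ a set of at most $\alpha$ many $\beta$-types, and $h$ generic for $Col(\omega,\alpha)$. If $V[h]\models p[T]=p[T\res\Z]$, then $T$ is $\beta$-complemented in $V[h]$.
\end{lemma}
\begin{proof}
In $V[h]$, write $\Z=\{t_\beta(s_i):i<\omega\}$. Let $R$ be the tree of attempts to build a real $x$ and pairs $c_n=(q_n,\tau_n)$, for $n<\omega$, such that $q_n\Vdash\tau_n\res n=x\res n$ and $t_\beta(s_i)$ relates $c_m$ to $c_n$ whenever $i\leq m\leq n$.

Suppose $x\notin p[T]$ lies in a $Col(\omega,\beta)$-extension of $V[h]$. Then $x=\tau_{h'}$ for some nice name $\tau\in V$ and some $V$-generic $h'\subseteq Col(\omega,\beta)$. Choose $q_n\in h'$ which forces $\tau\notin p[T]$ and decides $\tau\res n$ and $r(\tau,s_i)$ for all $i\leq n$. The pairs $(q_n,\tau)$ witness $x\in p[R]$.

By absoluteness, it remains only to see that $p[T]\cap p[R]=\emptyset$ in $V[h]$. Otherwise there are $x$, $f$ and $\langle c_n:n<\omega\rangle$ such that $(x,f)\in[T\res\Z]$ and $\langle c_n\rangle$ witnesses $x\in p[R]$. For each $i$, the type of $f\res i$ is in $\Z$. So for all large $n$, $q_n$ forces $r(\tau_n,f\res i)$ to have a fixed value $\xi_i$. For large $n$, $q_n$ also forces $f\res(i+1)\in T_{\tau_n}$. Thus $\xi_i>\xi_{i+1}\geq0$ for all $i$, which is impossible.
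\end{proof}

Next we extract a tree from a failure of Theorem \ref{main}.

\begin{lemma}\label{badtree}
Suppose some set of reals in $D$ is not in $Hom^*$, and let $\delta$ be the largest Suslin cardinal of $D$. Then there are an uncountable cardinal $\gamma<\kappa$ and a set $S\subseteq\delta$ in $V\cap D$, coding a $Col(\omega,\gamma)$-name $\dot T$ for a tree on $\omega\times\delta$, with the following properties.
\begin{enumerate}
\item\label{b:norm} For every $V$-generic $h:\omega\to\gamma$ in $V(\R^*)$, $p[\dot T_h]\cap\R^*$ codes the relations $\leq^*$ and $<^*$ of a norm from a set of reals onto $\delta$.
\item\label{b:beta} Let $g=G(\gamma)$, and let $T\in V[g]$ be the join of the trees $\dot T_{g_q}$ for $q\in\gamma^{<\omega}$. For each cardinal $\alpha\in[\gamma,\kappa)$ there is a cardinal $\beta(\alpha)\in(\alpha,\kappa)$ such that the trivial condition of $Col(\omega,\gamma)\times Col(\omega,\alpha)$ forces that $T$ is not $\beta(\alpha)$-complemented.
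\end{enumerate}
\end{lemma}
\begin{proof}
By Fact \ref{facts}(\ref{f:suslin}), $D$ contains a tree on $\omega\times\delta$ whose projection codes such a pair of relations and is not co-Suslin. Such trees are coded by sets of reals, so Lemma \ref{orbits} gives trees $T_h$ of this kind, and a generic $g'$ with $\langle T_{g'_q}:q\in\gamma^{<\omega}\rangle\in D$. By homogeneity $T_h=\dot T_h$ for a name $\dot T\in V$. The set
\[\{(q,t):q\Vdash t\in\dot T\}=\{(q,t):t\in T_{g'_{q'}}\text{ for all }q'\supseteq q\}\]
is in $V\cap D$. Let $S$ code it. This gives (\ref{b:norm}).

Fix $\alpha$. The model $V[G\res(\alpha+1)]$ is a $Col(\omega,\alpha)$-extension of $V[g]$. If $T$ were $\beta$-complemented there for every $\beta<\kappa$, then $p[T]\cap\R^*$ would be in $Hom^*$, whereas it is not co-Suslin in $D$. So $T$ fails to be $\beta$-complemented there for some $\beta$. Now $T$ is $\beta$-complemented just in case every $\dot T_{g_q}$ is. The failure is therefore unaffected by finite changes of the generic, and so it is forced by the trivial condition.
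\end{proof}

\section{Extending Hulls}\label{sec:hulls}

Let $\theta$ be a large regular cardinal.

\begin{definition}
Let $X\prec H_\theta$, with $|X|=\omega_1\subseteq X$. We call $X$ a guessing model if the following hold.
\begin{enumerate}[(G1)]
\item Every countable subset of $X$ is contained in a countable element of $X$.
\item Suppose $\rho\in X$ is an ordinal, $E\subseteq\rho$, and $E\cap a\in X$ for every countable $a\in X$. Then there is $E^*\in X$ such that $E^*\cap X=E\cap X$.
\end{enumerate}
\end{definition}

\begin{theorem}[Viale, Wei\ss\ {\cite[Section 4]{VW}}]\label{vw}
Under $PFA$, the guessing models are stationary in $P_{\omega_2}(H_\theta)$.
\end{theorem}

Fix a guessing model $X$. By (G1), $X\cap On$ is closed under suprema of $\omega$-sequences, since the closure of a countable set of ordinals in $X$ is again a countable element of $X$.

For $Y\prec H_\theta$ and $E$ a subset of some member of $Y$, let
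\[Y[E]=\{f(e):f\in Y\text{ is a function and }e\in E^{<\omega}\cap dom(f)\}.\]
Then $Y\subseteq Y[E]\prec H_\theta$. Say $Y$ is \emph{$\xi$-generated} if $Y=X[Y\cap V_\xi]$. Let $\mathbb P_{<\eta}$ be the full stationary tower. We say $Y$ \emph{captures} $\mathcal D\subseteq\mathbb P_{<\eta}$ if $Y\cap\bigcup a\in a$ for some $a\in\mathcal D\cap Y$. We use two ways of extending a hull.

\begin{fact}\label{extend}
\leavevmode
\begin{enumerate}
\item\label{e:meas} Suppose $|Y|<\chi$, $\mathcal U\in Y$ is a normal measure on $\chi$, and $\alpha\in\bigcap(\mathcal U\cap Y)$. Then $Y[\{\alpha\}]\cap V_\alpha=Y\cap V_\chi$.
\item\label{e:semi} (Woodin; see \cite[Section 2.5]{La04}.) Suppose $\eta$ is Woodin and $\mathcal D\subseteq\mathbb P_{<\eta}$ is dense. There are arbitrarily large inaccessible $\epsilon<\eta$ such that $\mathcal D\cap V_\epsilon$ is semi-proper in $\mathbb P_{<\epsilon}$. For such $\epsilon$, if $|Y|<\epsilon$ and $\epsilon,\mathcal D\in Y$, then there is $E\subseteq V_\epsilon$ of size $<\epsilon$ such that $Y[E]$ captures $\mathcal D\cap V_\epsilon$ and $Y[E]\cap V_\xi=Y\cap V_\xi$ for all $\xi\in Y\cap\epsilon$.
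\end{enumerate}
\end{fact}

The next lemma makes a given set generic over the collapse of an end-extension. It matters that the construction takes place in $V$, where $\omega_1$ has not been collapsed.

\begin{lemma}\label{absorb}
Let $\lambda<\eta$ be in $X$, with $\lambda$ inaccessible and $\eta$ Woodin. Suppose $Y$ is $\lambda$-generated, $|Y|<\lambda$, and $A\subseteq\nu<\lambda$. Then there is an $\eta$-generated $Y^*\supseteq Y$ with $Y^*\cap V_\lambda=Y\cap V_\lambda$ and the following property. If $N$ is the transitive collapse of $Y^*$ and $\bar\eta$ is the image of $\eta$, then $\bar\eta>\nu$ and there is an $N$-generic $H\subseteq(\mathbb P_{<\bar\eta})^N$ in $V$ such that $A\in N[H]$.
\end{lemma}
\begin{proof}
We build an increasing chain of hulls, taking unions at limits, and write $Y$ for the current one.

First we code $A$. Let $\chi$ be the least measurable above $\lambda$, and let $\langle\chi_\iota:\iota<\chi\rangle\in X$ list the next $\chi$ measurables. Apply Fact \ref{extend}(\ref{e:meas}) repeatedly at $\chi$, until $Y\cap\chi$ has order type at least $\nu$. Then, for each $\xi<\nu$ in increasing order, let $\iota$ be the $\xi$th element of $Y\cap\chi$ and apply the same fact at $\chi_\iota$. Do so $\omega$ times if $\xi\in A$, and $\omega_1$ times if not. The hulls keep size $<\lambda$, and no step disturbs $Y\cap V_\lambda$ or the work done at smaller measurables. So at the end, for the $\xi$th element $\iota$ of $Y\cap\chi$,
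\begin{equation}\label{code}
\xi\in A\iff Y\cap\chi_\iota\in b_\iota,\qquad\text{where }b_\iota=\{c\subseteq\chi_\iota:cof(\sup c)=\omega\}.
\end{equation}

Next we capture the dense sets, in $\omega_1$ rounds. By (G1), write $X$ as an increasing union $\bigcup_{\alpha<\omega_1}a_\alpha$ of countable elements of $X$. At the start of round $\alpha$, choose a limit ordinal $\xi_\alpha\in X\cap\eta$ above $a_\alpha\cap\eta$, above the earlier $\xi_{\alpha'}$, and above all the cardinals at which extensions have been made. This is possible at limit rounds by (G1). The current hull is $\xi_\alpha$-generated.

Let $\langle\mathcal D_\iota:\iota<\vartheta\rangle\in X$ enumerate the dense subsets of $\mathbb P_{<\eta}$ of the form $f(e)$, where $f\in a_\alpha$ and $e\in V_{\xi_\alpha}$. Here $\vartheta<\eta$. Choose a sequence $\langle\epsilon_\iota:\iota<\vartheta\rangle\in X$ of inaccessibles below $\eta$ such that $\epsilon_\iota$ is above $\xi_\alpha$, $\vartheta$ and $\sup_{\iota'<\iota}\epsilon_{\iota'}$, and $\mathcal D_\iota\cap V_{\epsilon_\iota}$ is semi-proper. For each $\iota\in Y\cap\vartheta$ in increasing order, apply Fact \ref{extend}(\ref{e:semi}) at $\epsilon_\iota$ to capture $\mathcal D_\iota$. The hull has size $<\epsilon_\iota$ when we reach $\iota$. Each step preserves $Y\cap\vartheta$, $Y\cap V_{\xi_\alpha}$, and all earlier captures. The ordinals used in this round are bounded by $\sup_{\iota<\vartheta}\epsilon_\iota\in X\cap\eta$.

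Let $Y^*$ be the final hull. Any dense $\mathcal D\in Y^*$ has the form $f(e)$ with $f\in a_\alpha$ and $e\in Y^*\cap V_{\xi_\alpha}$, for some $\alpha$. Then $e$ was already in the hull at the start of round $\alpha$, so $\mathcal D$ was captured in that round. Hence
\[\{a\in\mathbb P_{<\eta}\cap Y^*:Y^*\cap\textstyle\bigcup a\in a\}\]
collapses to an $N$-generic filter $H$.\footnote{It is a filter because any $c\in Y^*$ with $Y^*\cap\bigcup c\in c$ is stationary, by elementarity.} The equivalence (\ref{code}) still holds for $Y^*$. So $A$ can be read off from $H$ and the collapse of $\langle b_\iota:\iota<\chi\rangle$.
\end{proof}

\section{Covering on a Cone}\label{sec:cone}

Fix a set of ordinals $S\subseteq\delta$. For a real $y$, let $\rho(y)=\omega_1^{L[S,y]}$. For $\zeta<\rho(y)$, let $A(y,\zeta)$ be the set of ordinals definable over $L_{\delta^+}[S,y]$ from $S$, $y$, and ordinals $\leq\zeta$, where $\delta^+$ is computed in $L[S,y]$. This set is countable in $L[S,y]$. Let $e(y,\zeta):\omega\to A(y,\zeta)$ be the least surjection in the canonical wellorder of $L[S,y]$.

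For a perfect tree $u$, let $u*y$ be the branch of $u$ whose turns at splitting nodes are given by $y$. If $u$ is pointed and $u\leq_T y$, then $u*y\equiv_T y$.

\begin{definition}
Suppose the real $x\leq_T y$ codes a pair $(u,i)$, where $u$ is a perfect tree and $i<\omega$. If the ordinals $e(u*y',\zeta)(i)$, for $y'\equiv_T y$, are all defined and equal, let $k_x(y,\zeta)$ be their common value. In all other cases $k_x(y,\zeta)$ is undefined. For a set of reals $\sigma$, let $K(\sigma,y,\zeta)$ be the closure of $\{\zeta\}$ under the partial functions $k_x(y,\cdot)$ for $x\in\sigma$.
\end{definition}

These objects depend only on the Turing degree of $y$. Since $K$ is defined as a closure,
\begin{equation}\label{trans}
\zeta\in K(\sigma,y,\zeta')\implies K(\sigma,y,\zeta)\subseteq K(\sigma,y,\zeta').
\end{equation}
Call a function from reals to ordinals a \emph{degree function} if it is constant on each Turing degree.

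\begin{lemma}[$AD^+$]\label{martin}
Let $F$ and $F'$ be degree functions. Suppose that the set of $y$ such that $F(y)<\rho(y)$ and $F'(y)\in A(y,F(y))$ is cofinal in the Turing degrees. Then there is a real $x$ such that $F'(y)=k_x(y,F(y))$ for all $y\geq_T x$. In particular, this holds if $F'\leq F<\rho$ on a cone.
\end{lemma}
\begin{proof}
For some $i$, the set of $y$ such that $F'(y)=e(y,F(y))(i)$ is cofinal. By Fact \ref{facts}(\ref{f:pointed}), it contains the branches of a pointed perfect tree $u$. Let $x$ code $(u,i)$. If $y'\equiv_T y\geq_T x$, then $u*y'$ is a branch of $u$ with the same degree as $y$. So $e(u*y',F(y))(i)=F'(y)$.
\end{proof}

Now work in $ZFC$. At a generic degree these objects lie in the ground model.

\begin{lemma}\label{ground}
Let $\alpha\leq\beta$ be infinite cardinals. Let $h_0$ be $Col(\omega,\alpha)$-generic over $V$, let $h_1$ be $Col(\omega,\beta)$-generic over $V[h_0]$, and let the real $y$ be a generic enumeration of the reals of $V[h_0][h_1]$. Then the ordinal $\rho_\beta=\rho(y)$ and the function
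\[K_{\alpha,\beta}:\zeta\mapsto K(\R^{V[h_0]},y,\zeta)\qquad(\zeta<\rho_\beta)\]
belong to $V$ and do not depend on the generics. Moreover, $\rho_\beta\leq(2^\beta)^+$ and $|K_{\alpha,\beta}(\zeta)|\leq2^\alpha$ in $V$.
\end{lemma}
\begin{proof}
Changing finitely many entries of the enumeration does not change its Turing degree. So $\rho(y)$ and the values $k_x(y,\zeta)$, for $x\in V[h_0]$, are decided in $V[h_0][h_1]$. By homogeneity they are decided in $V[h_0]$. Thus $K(\R^{V[h_0]},y,\zeta)$ is definable in $V[h_0]$ from parameters in $V$, and has size at most $(2^\alpha)^V$ there. Homogeneity of $Col(\omega,\alpha)$ puts it in $V$. Finally, $\rho(y)\leq\omega_1^{V[h_0][h_1][y]}=((2^\beta)^+)^V$.
\end{proof}

\section{Countable Cofinality}\label{sec:omega}

Besides Theorem \ref{vw}, the only consequence of $PFA$ we use is that every set of ordinals has a sharp. This follows from the failure of $\square_\lambda$ for all uncountable $\lambda$ \cite{To} and Jensen's covering lemma.

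\begin{theorem}[$PFA$]\label{cofomega}
If $\kappa$ is a limit of Woodin cardinals and $cof(\kappa)=\omega$, then every set of reals in $D(V,\kappa)$ is in $Hom^*$.
\end{theorem}
\begin{proof}
Suppose not. Take $\delta$, $\gamma$, $S$, $g$, $T$ and $\alpha\mapsto\beta(\alpha)$ from Lemma \ref{badtree}. Let $Z\in V$ be a set of ordinals coding $V_\kappa$, $\gamma$, $\delta$ and $S$. In $V$, choose cardinals
\[\beta(\gamma)<\lambda_0<\eta_0<\beta_0<\lambda_1<\eta_1<\beta_1<\cdots\]
cofinal in $\kappa$, where $\lambda_k$ is inaccessible, $\eta_k$ is Woodin, and $\beta_k=\beta(\eta_k)$. Let $X\prec H_\theta$ be a guessing model containing these sequences and $Z^\#$.

Let $X_0=X[\gamma]$. Given $X_k$, obtain $X_{k+1}$ from Lemma \ref{absorb} with $\lambda=\lambda_k$ and $\eta=\eta_k$, taking $A$ to code $V_{\eta_{k-1}+1}$ if $k>0$. Let $H_k$ be the resulting filter. Set $X_\omega=\bigcup_kX_k$, let $\pi:P\to X_\omega$ be the inverse of the transitive collapse, and write $\bar a$ for $\pi^{-1}(a)$. All of these objects are in $V$, and
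\begin{equation}\label{generated}
X_\omega\cap V_{\lambda_0}\subseteq X_0,\qquad X_\omega\cap V_{\lambda_{k+1}}\subseteq X_{k+1}\subseteq X[V_{\eta_k}].
\end{equation}
Each $H_k$ is generic over $P$, and $H_k\in V_{\eta_k+1}\in P[H_{k+1}]$. Also $\eta_k<\bar\eta_{k+1}\leq\eta_{k+1}$, so $\bar\kappa=\kappa$. Since $\pi$ is the identity on $\gamma+1$, it extends to an elementary map $\pi:P[g]\to H_\theta[g]$. Let $\bar T=\pi^{-1}(T)$. Define
\[M_k=P[H_k][G\res(\bar\eta_k+1)],\qquad N_k=P[H_k][G\res(\bar\beta_k+1)],\]
and let $\sigma_k=\R\cap M_k$. Then $M_k\subseteq N_k\subseteq M_{k+1}$. The model $M_k$ is a $Col(\omega,\bar\eta_k)$-extension of $P$ and of $P[g]$. The model $N_k$ is a $Col(\omega,\bar\beta_k)$-extension of $P[g]$ and of each $M_j$ with $j\leq k$. The sets $\sigma_k$ and $\R\cap N_k$ are invariant, and they are countable in $D$.

\begin{claim}\label{inD}
$\R^*=\bigcup_k\sigma_k$ and $\bar S\in D$. Moreover, Lemma \ref{badtree}(\ref{b:norm}) holds for the name coded by $\bar S$, with $\bar\delta$ in place of $\delta$.
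\end{claim}
\begin{proof}
A real in $V[G\res\alpha]$ has a name in $V_{\eta_k}\subseteq P[H_{k+1}]$ for all large $k$. So $\R^*=\bigcup_k\sigma_k$. As the $M_k$ form a chain of collapse extensions of $P$, it follows that $\R^*$ is the set of reals of a symmetric collapse of $P$ at $\kappa$ (see \cite[Section 3.1]{La04}).

The collapse of $Z^\#$ is the true $\bar Z^\#$, because $\pi$ maps it into $Z^\#$. So $L[\bar Z]$ has the same theory as $L[Z]$, and $\R^*$ is also the set of reals of a symmetric collapse of $L[\bar Z]$. Now $G$ is generic over $L[Z]$ with symmetric reals $\R^*$, and $L(S,\R^*)\subseteq D$. Thus $L[Z]$ satisfies that in its symmetric collapse, $L(S,\R^*)\models AD^+$ and Lemma \ref{badtree}(\ref{b:norm}) holds. The same statements are therefore true of $\bar S$ and $\bar\delta$.

In particular, $\bar S\subseteq\bar\delta$ is coded by a set of reals in $L(\bar S,\R^*)$. This is a model of $AD^+$ contained in $V(\R^*)$, so all its sets of reals are in $D$.
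\end{proof}

\begin{claim}\label{smaller}
$\bar\delta<\delta$. Hence $\bar T$ is weakly homogeneous in $D$.
\end{claim}
\begin{proof}
Work in $V[g]$, and let $\Z$ be the set of $\beta(\gamma)$-types of the nodes $s\in X_\omega\cap\delta^{<\omega}$. Each of these types has a name in $X_\omega\cap V_{\lambda_0}\subseteq X_0$, so $|\Z|\leq\gamma$. By Lemmas \ref{complement} and \ref{badtree}(\ref{b:beta}), some real in $V[G\res(\gamma+1)]$ is in $p[T]\setminus p[T\res\Z]$. But $\pi$ maps $\bar T$ into $T\res\Z$. So $p[\bar T]\cap\R^*$ is a proper subset of $p[T]\cap\R^*$.

Choose a component of the join in which the inclusion is proper. It gives a norm $\varphi:U\to\delta$ with relations $\leq^*,<^*$ and a norm $\bar\varphi:\bar U\to\bar\delta$ with relations $\leq^{**},<^{**}$, such that ${\leq^{**}}\subseteq{\leq^*}$ and ${<^{**}}\subseteq{<^*}$. Then $\bar U\subseteq U$. If $x\in\bar U$ and $x'\in\R^*$, then one of $x'\leq^{**}x$ and $x<^{**}x'$ holds, while only one of $x'\leq^*x$ and $x<^*x'$ can hold. So $x'\leq^{**}x$ if and only if $x'\leq^*x$.

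Thus $\bar U$ is an initial segment of $U$, and $\bar\varphi=\varphi\res\bar U$. The relations differ, so $\bar U\neq U$, and hence $\bar\delta<\delta$. Since $\bar T\in L[\bar S,g]\subseteq D$, Fact \ref{facts}(\ref{f:wh}) applies.
\end{proof}

Fix measures $\langle\mu_n:n<\omega\rangle\in D$ witnessing that $\bar T$ is weakly homogeneous. From now on, $r$, $\rho(y)$, $A$, $k_x$ and $K$ are defined from $\bar T$, $\bar S$ and $\bar\delta$. Since $\bar Z^\#\in P$, generic extensions of $P$ compute them correctly. We identify nodes in $\bar\delta^{<\omega}$ with ordinals below $\bar\delta$.

Work in $D$. The \emph{pattern} of a node $s$ at a real $y$ is the equivalence relation ``$r(x,s)=r(x',s)$'' on $\{x:x\leq_T y\}\setminus p[\bar T]$. By countable completeness, $\mu_n$-almost all nodes have the same pattern at $y$. Let $s_n(y)$ be the least node with that pattern. Then $s_n$ is a degree function.

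Suppose $y$ computes a code for $g$ and $L[\bar S,y]\models CH$. The pattern of $s_n(y)$ is coded by a real of $L[\bar S,y]$. By $CH$, that real is definable over $L_{\bar\delta^+}[\bar S,y]$ from an ordinal below $\rho(y)$, and therefore so is $s_n(y)$. Let $F_n(y)$ be the least $\zeta$ such that $s_n(y)\in A(y',\zeta)$ for some $y'\equiv_T y$, and $0$ if there is none. By Fact \ref{facts}(\ref{f:ch}), on a cone such a $\zeta$ exists and the degree function $F_n$ is below $\rho$.

We now choose a countable family $\F\in D$ of degree functions, each below $\rho$ on a cone. We write $C(y)=\{F(y):F\in\F\}$.

\emph{Case 1: $\sup_nF_n<\rho$ on a cone.} Let $\F=\{\sup_nF_n\}$.

\emph{Case 2: $\sup_nF_n=\rho$ on a cone.} Then $D$ satisfies that there is an $\omega$-sequence of degree functions below $\rho$ whose supremum is $\rho$ on a cone. Such sequences are coded by sets of reals, and the only parameters in this statement are $\bar S,\bar\delta\in V$. Lemma \ref{orbits} gives an invariant countable set of such sequences. Let $\F_0$ be the set of their terms. For each $F\in\F_0$, add the pointwise supremum of $\{F'\in\F_0:F'<F\text{ on a cone}\}$, and call the resulting family $\F$. Then $\F$ is invariant. On a cone, all comparisons between members of $\F_0$ have their eventual values, so $C(y)$ is closed and unbounded in $\rho(y)$.

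In either case, each $F_n$ is bounded on a cone by some member of $\F$.

\begin{claim}\label{coherence}
There are $j<j'<\omega$ and $z\in\R^*$ such that the following hold for all $y\geq_T z$.
\begin{enumerate}[(a)]
\item If $\zeta\leq\zeta'$ are in $C(y)$, then $\zeta\in K(\sigma_j,y,\zeta')$.
\item If $\zeta\leq\zeta'$ are in $C(y)$, then $K(\sigma_j,y,\zeta')\cap\zeta\subseteq K(\sigma_{j'},y,\zeta)$.
\item For each $n$, there is $\zeta\in C(y)$ such that $s_n(y)\in K(\sigma_j,y,\zeta)$.
\end{enumerate}
\end{claim}
\begin{proof}
Apply Lemma \ref{martin} to each pair $F'\leq F$ from $\F$, where the inequality holds on a cone. Also apply it to each $s_n$, together with some $F\in\F$ bounding $F_n$ on a cone. By countable choice for reals in $D$, one real codes all the resulting witnesses $x$. That real is in some $\sigma_j$. This gives (a) and (c) on a cone.

For any $y$ and $F\in\F$, the elements of $K(\sigma_j,y,F(y))$ are the values at $y$ of the partial degree functions
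\[y\mapsto k_{x_1}(y,k_{x_2}(y,\dots k_{x_m}(y,F(y))\dots)),\qquad x_1,\dots,x_m\in\sigma_j,\quad m\geq0.\]
As $F$ varies, these form a countable family in $D$. Let $J$ be one of them and let $F'\in\F$. By Turing determinacy, the statement ``$J(y)$ is defined and less than $F'(y)$'' either holds on a cone or fails on a cone. If it holds, Lemma \ref{martin} gives $x$ such that $J(y)=k_x(y,F'(y))$ for all $y\geq_T x$. Choose $j'>j$ such that $\sigma_{j'}$ contains these countably many reals $x$. This gives (b) on a cone. Let $z$ compute bases for all of the countably many cones mentioned so far.
\end{proof}

Fix $k>j'$ such that $z\in M_k$. Write $\rho^*=\rho_{\beta_k}$, $K_j=K_{\eta_j,\beta_k}$ and $K_{j'}=K_{\eta_{j'},\beta_k}$ for the objects that Lemma \ref{ground} defines in $V$ from $S$. They belong to $X$. Let $y\in\R^*$ be an enumeration of $\R\cap N_k$ which is generic over $N_k$. Every real of $N_k$ is recursive in $y$, so $z\leq_T y$. Lemma \ref{ground}, applied in $P$, gives
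\[\rho(y)=\bar\rho^*,\qquad K(\sigma_j,y,\zeta)=\bar K_j(\zeta),\qquad K(\sigma_{j'},y,\zeta)=\bar K_{j'}(\zeta).\]

The generic enumerations form a comeager set in $D$. On this set each $F\in\F$ takes only countably many values, all below $\bar\rho^*$, and is unaffected by finite changes of the enumeration. Every set of reals in $D$ has the Baire property, so $F$ is constant on a comeager set of enumerations. Choose $y$ in all of these comeager sets, and let $C=C(y)$. Then $C$ is definable in $D$ from $\F$ and $\R\cap N_k$. In Case 2 it follows that $C$ is invariant, so $C\in V$.

\begin{claim}\label{cover}
There is $W\subseteq\bar\rho^*$ in $P$, of size at most $\bar\eta_k$ in $P$, such that $W\cap C$ is cofinal in $C$.
\end{claim}
\begin{proof}
In Case 1, $C$ is a singleton and we take $W=C$. So assume Case 2 and work in $V$, where $C$ is a club in $\bar\rho^*$. Since $\rho^*<\lambda_{k+1}$, (\ref{generated}) shows that every element of $X_\omega\cap\rho^*$ has the form $f(e)$ with $f\in X$ and $e\in V_{\eta_k}$.

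Suppose first that $cof(\bar\rho^*)=\omega$. Choose $\langle\zeta_n:n<\omega\rangle$ cofinal in $C$, and write $\pi(\zeta_n)=f_n(e_n)$ as above. By (G1), some countable $a\in X$ contains every $f_n$. Let $W$ be the collapse of $\{f(e):f\in a,\ e\in V_{\eta_k}\}\cap\rho^*$.

Now suppose $cof(\bar\rho^*)>\omega$. It is enough to show $cof(\rho^*)\leq\eta_k$. For then $P$ contains a club $W\subseteq\bar\rho^*$ of order type at most $\bar\eta_k$, and $W\cap C$ is unbounded.

Assume instead that $cof(\rho^*)>\eta_k$. For $f\in X$, the set $f[V_{\eta_k}]\cap\rho^*$ is bounded by an element of $X\cap\rho^*$. So $X\cap\rho^*$ is cofinal in $X_\omega\cap\rho^*$. As $X\cap On$ is closed under suprema of $\omega$-sequences, $\pi^{-1}[X\cap\rho^*]$ is an $\omega$-closed unbounded subset of $\bar\rho^*$. It therefore meets $C$ unboundedly. So
\[C^*=\pi[C]\cap X\]
is cofinal in $X\cap\rho^*$, and its order type has uncountable cofinality. By Claim \ref{coherence}, (\ref{trans}) and the elementarity of $\pi$, for $\zeta\leq\zeta'$ in $C^*$ we have
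\begin{equation}\label{chain}
K_j(\zeta)\subseteq K_j(\zeta')\qquad\text{and}\qquad K_j(\zeta')\cap\zeta\subseteq K_{j'}(\zeta).
\end{equation}

Let $E=\bigcup_{\zeta\in C^*}K_j(\zeta)\cap\rho^*$. This is an increasing union of elements of $X$, of uncountable cofinality. So for each countable $a\in X$ there is $\zeta\in C^*$ such that $E\cap a=K_j(\zeta)\cap\rho^*\cap a$, and this set is in $X$. By (G2) there is $E^*\subseteq\rho^*$ in $X$ with $E^*\cap X=E\cap X$.

Since $C^*\subseteq E^*$, elementarity shows that $E^*$ is cofinal in $\rho^*$. For $\zeta\in C^*$, (\ref{chain}) gives $E^*\cap\zeta\cap X\subseteq K_{j'}(\zeta)$. Both $E^*\cap\zeta$ and $K_{j'}(\zeta)$ are in $X$, so $E^*\cap\zeta\subseteq K_{j'}(\zeta)$. Thus $|E^*\cap\zeta|\leq2^{\eta_{j'}}$ for all $\zeta\in X\cap\rho^*$, and by elementarity for all $\zeta<\rho^*$. Then
\[cof(\rho^*)\leq(2^{\eta_{j'}})^+<\eta_k,\]
a contradiction.
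\end{proof}

Let $W^*=\bigcup_{\zeta\in W}\bar K_j(\zeta)$. Then $W^*\in P$, and it has size at most $\bar\eta_k$ there. By (a) and (c) of Claim \ref{coherence}, together with (\ref{trans}) and Claim \ref{cover}, $s_n(y)\in W^*$ for every $n$. In $P[g]$, let $\Z$ be the set of $\bar\beta_k$-types, with respect to $\bar T$, of the nodes in $W^*$.

\begin{claim}
$M_k\models p[\bar T]=p[\bar T\res\Z]$.
\end{claim}
\begin{proof}
Let $x\in p[\bar T]\cap M_k$. In $D$, take a tower $\langle\mu_{n_i}:i<\omega\rangle$ for $x$ as in Fact \ref{facts}(\ref{f:wh}). The nodes with the same pattern at $y$ as $s_{n_i}(y)$ form a set in $\mu_{n_i}$. So there is $f$ such that $(x,f)\in[\bar T]$ and each $f\res i$ has the same pattern at $y$ as $s_{n_i}(y)$.

Recall that $N_k$ is a $Col(\omega,\bar\beta_k)$-extension of $P[g]$, and that all its reals are recursive in $y$. By Remark \ref{pattern}, $f\res i$ and $s_{n_i}(y)$ have the same $\bar\beta_k$-type in $P[g]$. Hence $(x,f)\in[\bar T\res\Z]$. By absoluteness, $x\in p[\bar T\res\Z]$ holds in $M_k$.
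\end{proof}

Apply Lemma \ref{complement} in $P[g]$. It shows that $\bar T$ is $\bar\beta_k$-complemented in $M_k$, which is a $Col(\omega,\bar\eta_k)$-extension of $P[g]$. Since $\beta_k=\beta(\eta_k)$, this contradicts Lemma \ref{badtree}(\ref{b:beta}) and the elementarity of $\pi$.
\end{proof}

\section{The General Case}\label{sec:general}

A counterexample of uncountable cofinality reflects to one of countable cofinality.

\begin{theorem}[$PFA$]\label{uncountable}
If $\kappa$ is a limit of Woodin cardinals and $cof(\kappa)>\omega$, then every set of reals in $D(V,\kappa)$ is in $Hom^*$.
\end{theorem}
\begin{proof}
Suppose not, and take $\gamma$, $S$, $g$, $T$ and $\alpha\mapsto\beta(\alpha)$ from Lemma \ref{badtree}. Let $Z\in V$ be a set of ordinals coding $V_\kappa$ and $S$, and let $I$ be the class of Silver indiscernibles for $L[Z]$. They are also indiscernible for $L(S,\R^*)$, with $S$ and reals as parameters. For each formula $\psi$, let
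\[B_\psi=\{(x,x')\in\R^*\times\R^*:L(S,\R^*)\models\psi(x,x',S,\vec c\,)\},\]
where $\vec c$ is any increasing tuple from $I$ of the right length. Each $B_\psi$ is invariant and belongs to $D$.

Fix $\xi<\kappa$. The reals of $V[G\res\xi]$ are countable in $D$. By countable choice for reals in $D$, there is a least $\xi'<\kappa$ such that every $x\in dom(B_\psi)\cap V[G\res\xi]$ has some $x'\in V[G\res\xi']$ with $(x,x')\in B_\psi$. The function $(\psi,\xi)\mapsto\xi'$ is invariant, so it is in $V$. Since $cof(\kappa)>\omega$, there is a limit of Woodin cardinals $\kappa'\in(\gamma,\kappa)$ of cofinality $\omega$ which is closed under this function and under $\alpha\mapsto\beta(\alpha)$. Let $\sigma=\bigcup_{\xi<\kappa'}\R^{V[G\res\xi]}$.

Every element of $L(S,\R^*)$ is ordinal definable there from $S$ and a real. So, by the choice of $\kappa'$, the sets definable in $L(S,\R^*)$ from $S$ and members of $\sigma\cup I$ form an elementary substructure whose reals are exactly $\sigma$. Its transitive collapse is a model of $AD^+$ containing all ordinals. It also contains $p[T]\cap\sigma$, since $T$ is definable from $S$ and a code for $g$. Hence $L(p[T]\cap\sigma,\sigma)\models AD^+$. As $p[T]\cap\sigma\in V(\sigma)$, this set belongs to the derived model at $\kappa'$ given by $G\res\kappa'$.

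By Theorem \ref{cofomega}, it belongs to the $Hom^*$ of that model. So there are a cardinal $\alpha\in[\gamma,\kappa')$ and a tree $R\in V[G\res(\alpha+1)]$ such that $p[R]\cap\sigma=\sigma\setminus p[T]$. Since $\beta(\alpha)<\kappa'$, homogeneity shows that $T$ is $\beta(\alpha)$-complemented in $V[G\res(\alpha+1)]$. This contradicts Lemma \ref{badtree}(\ref{b:beta}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{cofomega} and \ref{uncountable}, $P(\R^*)\cap D=Hom^*$. So every set of reals is Suslin in $D$, and $D\models AD_\R$.

It is known that this implies $\Theta^D<\kappa^+$ (see \cite{LT}). We give an argument which also computes the cofinality. For $\alpha<\kappa$, consider the sets in $Hom^*$ with witnessing trees in $V[G\res\alpha]$, and let $w_\alpha$ be the supremum of their Wadge ranks. Each such set is determined by its restriction to $V[G\res\alpha]$. So there are only countably many of them in some $V[G\res\alpha']$, and their join is in $Hom^*$. Hence $w_\alpha<\Theta^D$.

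The sequence $\langle w_\alpha:\alpha<\kappa\rangle$ is nondecreasing and cofinal in $\Theta^D$. It is invariant, so it is in $V$. Thus $cof(\Theta^D)=cof(\kappa)$ in $V$. Finally, $\Theta^D\leq\kappa^+$, because in $V[G]$ the set $\R^*$ has size at most $|\kappa|$ and $(\kappa^+)^V$ remains a cardinal. Therefore $\Theta^D<\kappa^+$.
\end{proof}

\begin{corollary}[$PFA$]
For every limit of Woodin cardinals $\kappa$, $D(V,\kappa)=L(Hom^*,\R^*)$, and this model satisfies $\Theta_0<\Theta$ and the negation of $LSA$.
\end{corollary}
\begin{proof}
The equality is immediate from Theorem \ref{main}. Under $AD^++AD_\R$, the Solovay sequence has limit length and there is no largest Suslin cardinal.
\end{proof}

\begin{corollary}\label{supercompact}
Suppose $\kappa$ is a limit of Woodin cardinals and there is a supercompact cardinal below $\kappa$. Then $D(V,\kappa)\models AD_\R$ and $\Theta^{D(V,\kappa)}<\kappa^+$.
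\end{corollary}
\begin{proof}
Baumgartner's iteration for $PFA$ has size less than $\kappa$, so there is a $V$-generic $h$ for it in $V(\R^*)$. In $V[h]$, $\kappa$ is still a limit of Woodin cardinals and $\kappa^+$ is unchanged. Since $V(\R^*)$ is a symmetric collapse of $V[h]$, we have $D(V[h],\kappa)=D(V,\kappa)$. Apply Theorem \ref{main} in $V[h]$.
\end{proof}

We do not know whether a strongly compact cardinal suffices in Corollary \ref{supercompact}.

\end{document}
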